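\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\tu{\tilde u}
\def\te{\tilde\varepsilon}
\def\cL{\mathcal L}
\def\cB{\mathcal B}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\ti{t_{\rm in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.}

\title[Stable two-bubble blow up]{Stable two-bubble blow up for the radial $L^2$ critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

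\begin{abstract}
We consider radial solutions of the two dimensional equation $i\pa_tu+\Delta u+|u|^2u=0$. The only blow up known to be stable is the log-log collapse of a single ground state. We exhibit a second stable regime. For an open set of radial $H^2$ data, of mass slightly above twice that of the ground state, the solution blows up in finite time and stays close to the sum of two concentric ground states with widely separated scales. It concentrates at least twice the ground state mass. The inner bubble has subcritical mass and is confined by the outer one. No spectral assumption is made. We also compute the ratio of the two scales. If one explicit integral is nonzero, which we do not prove, this ratio tends to zero and the blow up speed exceeds the log-log speed by more than any power of $|\log(T-t)|$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

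We study singularity formation for radial solutions of
\begin{equation}\label{nls}
i\pa_tu+\Delta u+|u|^2u=0,\qquad (t,x)\in[0,T)\times\R^2,\qquad u(0)=u_0.
\end{equation}
The Cauchy problem is locally well posed in $H^1$, see \cite{GV}, and a finite lifespan $T$ forces $\|\nabla u(t)\|_{L^2}\to\infty$. The flow preserves
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4,$$
and the scaling symmetry leaves $M$ unchanged. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, let $Q_\la=\la^{-1}Q(\cdot/\la)$, and let $M_Q=M(Q)=\|\nabla Q\|_{L^2}^2$. Weinstein's inequality \cite{W1}
\begin{equation}\label{GN}
2E(f)\geq\big(1-M(f)/M_Q\big)\|\nabla f\|_{L^2}^2
\end{equation}
shows that blow up requires $M(u)\geq M_Q$. Conversely, every radial $H^1$ solution with $E(u)<0$ blows up in finite time \cite{OT}. A radial solution with $T<\infty$ converges in $L^2$ outside every neighborhood of the origin \cite[Theorem 1.2]{KK}; see \cite{Zh} for the non radial case. Hence
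$$|u(t)|^2\rightharpoonup m_*\delta_0+|u^*|^2\quad\text{as }t\to T,$$
where $u^*\in L^2$ and $m_*$ is the concentrated mass.

\subsection{Known blow up dynamics}

\quad

\smallskip
{\it (i) The log-log regime.} Following Perelman \cite{P}, Merle and Rapha\"el \cite{MR1,MR2,MR3,R} described the solutions of negative energy and mass slightly above $M_Q$. They collapse as one ground state, with
$$m_*=M_Q,\qquad \|\nabla u(t)\|_{L^2}\sim\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2},$$
and this behavior is stable in $H^1$. In dimension two the proof uses a spectral property checked numerically in \cite{FMR}.

\smallskip
{\it (ii) The pseudo conformal regime.} Bourgain and Wang \cite{BW} built solutions with speed $(T-t)^{-1}$; see also \cite{KS}. Merle, Rapha\"el and Szeftel \cite{MRS} proved that the Bourgain--Wang solutions are unstable: they are limits both of log-log solutions and of scattering solutions.

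\smallskip
{\it (iii) Several bubbles.} Simultaneous blow up at distinct points was obtained in \cite{M,Fan,RSZ}. Martel and Rapha\"el \cite{MaR} built bubbles of equal size which sit at the vertices of a polygon and collide. These solutions are not radial, and they are not obtained for open sets of data.

\smallskip
In the radial class, (i) is the only regime known to be stable. It is commonly regarded as the generic one at any mass, see \cite{Fib}. The theorem of \cite{MRS} supports this view. A bubble which does not follow the log-log law should lie on a threshold, so concentric bubbles should collapse together only for exceptional data. We show that this expectation is wrong.

\subsection{Statement of the result}

\begin{Thm}[Stable two-bubble blow up]\label{thm1}
There are universal constants $\alpha^*,c,C>0$ with the following property. For every $0<\alpha<\alpha^*$ there is a nonempty open set $\mathcal O_\alpha\subset H^2_{\rm rad}(\R^2)$ of data with $2M_Q<M(u_0)<2M_Q+\alpha$ such that, for $u_0\in\mathcal O_\alpha$:

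{\rm (i)} The solution of \eqref{nls} blows up at a finite time $T$.

{\rm (ii)} For all $t\in[0,T)$,
$$u(t)=e^{i\gamma(t)}Q_{\la(t)}+e^{i\vartheta(t)}Q_{\mu(t)}+w(t),\qquad \|w(t)\|_{L^2}+\mu(t)\|\nabla w(t)\|_{L^2}\leq C\sqrt\alpha,$$
with
$$\la(t)\leq e^{-c/\alpha}\mu(t),\qquad \mu(t)\leq\sqrt{T-t}.$$

{\rm (iii)} With $\ell(t)=\log(\mu(t)/\la(t))$, the concentrated mass satisfies
$$2M_Q+c\,\limsup_{t\to T}\frac1{\ell(t)}\leq m_*<2M_Q+\alpha.$$
\end{Thm}

The evolution of $\ell$ is governed by one number. For $\omega>0$, the radial modes of frequency $\omega$ of the flow linearized at $Q$ solve
\begin{equation}\label{sys}
(-\Delta+1-\omega)f_1=Q^2(2f_1+f_2),\qquad(-\Delta+1+\omega)f_2=Q^2(2f_2+f_1).
\end{equation}
We shall see that there are smooth real solutions $(\phi_1,\phi_2)$ for $\omega=1$ and $(g_1,g_2)$ for $\omega=2$, unique up to the sign of the latter, such that as $r\to\infty$
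\begin{equation}\label{asym}
\begin{gathered}
\phi_1=\log r+c_\phi+O(e^{-r}),\qquad g_1=r^{-1/2}\cos(r+r_0)+O(r^{-3/2}),\\
|\phi_2|+|g_2|=O(e^{-r}).
\end{gathered}
\end{equation}
We set
$$\Gamma=\int_{\R^2}Q\big[(\phi_1^2+2\phi_1\phi_2)g_1+(\phi_2^2+2\phi_1\phi_2)g_2\big].$$

\begin{Thm}[Law of the ratio of the scales]\label{thm2}
For $u_0\in\mathcal O_\alpha$ and $t\in[0,T)$,
\begin{equation}\label{law}
\ell(t)^3=\big(1+O(\alpha^{1/3})\big)\ell(0)^3+\Big(\frac{3\Gamma^2Q(0)^2}{2\pi^2}+O(\alpha^{1/3})\Big)\int_0^t\frac{dt'}{\mu(t')^2}.
\end{equation}
In particular, if $\Gamma\neq0$ and $\alpha$ is small, then $\la(t)/\mu(t)\to0$ and, for $t$ close to $T$,
\begin{equation}\label{rate}
\|\nabla u(t)\|_{L^2}\geq\frac{\exp\big(c|\log(T-t)|^{1/3}\big)}{\sqrt{T-t}}.
\end{equation}
\end{Thm}

\noindent{\it Comments on the result}

\smallskip
{\it 1. Comparison with previous works.} Theorem \ref{thm1} shows that one-bubble log-log solutions are not dense among radial $H^2$ blow up solutions. To our knowledge, concentric bubbles had not been constructed for \eqref{nls}, even for exceptional data. They have been constructed for energy critical dispersive models \cite{J,JK,KP,HK}, with no stability statement, and they are ruled out for the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO}. In \cite{MRS} the background is flat at the blow up point, and a bubble of slightly subcritical mass bounces and scatters. Here the background does not vanish at the origin, and the same bubble is trapped.

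\smallskip
{\it 2. On the constant $\Gamma$.} Theorem \ref{thm1} and \eqref{law} are unconditional. We have not been able to prove that $\Gamma\neq0$, so \eqref{rate} is conditional on this Fermi golden rule. Whatever the value of $\Gamma$, (iii) gives an alternative for each $u_0\in\mathcal O_\alpha$: either $\la/\mu\to0$, so that the solution is a bubble tower, or $m_*$ is not an integer multiple of $M_Q$.

\smallskip
{\it 3. What is not claimed.} Stability is proved in $H^2_{\rm rad}$, not in $H^1_{\rm rad}$. We expect a translation of the inner bubble to be an unstable direction, so the symmetry should be essential. We also expect $\mu$ to follow the log-log law, but we do not prove it. The log-log theory is not used.

\smallskip
{\it 4. Borrowed ideas.} The conformal modulation and the orthogonality conditions are those of \cite{MRS}. Lemma \ref{regular} adapts the incoming/outgoing Duhamel argument of \cite{KTV}. The logarithmic Volterra equation of Lemma \ref{matching} is of the type met for planar point interactions \cite{CCT}. Damping by radiation goes back to \cite{Si,SW}. The factorization in Appendix A is in the spirit of \cite{CGNT} and of T.~Kim \cite{Kim}, who excluded embedded eigenvalues; see \cite{Li} for earlier results on this spectrum. We include a short proof of the radial statement that we need.

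\subsection{Strategy of the proof}

\quad

\step{1}{Formal dynamics} The inner bubble acts on the outer field like a small obstacle. For $\la\ll r\ll\mu$ this field is close to $q\log(r/\la)$, with $|q|\approx Q(0)/(\mu\ell)$. The layer costs an energy $\pi Q(0)^2/(\mu^2\ell)$, which decreases when $\la$ decreases. If the inner bubble has mass $M_Q-\eta$, we find
\begin{equation}\label{formal}
c_0\la_{tt}=\frac{\eta}{\la^3}-\frac{\pi|q|^2}{\la},\qquad\eta_t=-\frac{\Gamma^2}{\pi}\la^2|q|^4,\qquad c_0=\frac14\|rQ\|_{L^2}^2.
\end{equation}
For $\eta>0$ the first equation has the {\it stable} equilibrium $\eta=\pi\la^2|q|^2$. There the second one reads $\eta_t=-\pi^{-2}\Gamma^2|q|^2\eta$. Thus $\eta$ cannot vanish while $\mu$ stays bounded below, and the inner bubble cannot collapse alone.

\step{2}{Variational trapping} We define $\eta$ as a localized functional of $u$. As long as $\eta\geq0$, the conservation laws keep $u$ close to two ground states with $\ell\gtrsim1/\alpha$.

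\step{3}{Derivation of \eqref{formal} and damping} We work on time windows of length comparable to $\mu^2$, where no high frequency wave comes in from outside. A frequency analysis in the time variable of the inner bubble gives \eqref{formal} and a Volterra equation for $q$. The memory in this equation damps the oscillations of $\la$ about its equilibrium. This closes a bootstrap on a H\"older norm of $\log\la$.

\smallskip
Section \ref{sec2} contains the linear tools. Section \ref{sec3} sets up the bootstrap, Section \ref{sec4} closes it, and Section \ref{sec5} deduces the theorems.

\medskip
\noindent{\bf Notations:} All functions of space are radial, and $r$ is the radial variable. We write $(f,g)=\Re\int f\bar g$, $\Lambda=1+r\pa_r$, and
$$Vf=2Q^2f+Q^2\bar f,\qquad Hf=-\Delta f+f-Vf=L_+\Re f+iL_-\Im f,$$
where $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. We set
$$\cL=-iH=\cL_0+W,\qquad\cL_0=i(\Delta-1),\qquad W=iV,\qquad R(f)=Q(2|f|^2+f^2).$$
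The spaces $L^2_\pm$ and $\cH$ have the norms
$$\|f\|_\pm=\|e^{\pm r/10}f\|_{L^2},\qquad\|f\|_\cH^2=\|\nabla f\|_{L^2}^2+\|f\|_-^2.$$
Recall that $|f(r)|\lesssim\|f\|_\cH(1+|\log r|)^{1/2}$ and that $C_c^\infty(\R^2)$ is dense in $\cH$. We fix a smooth even cutoff $\chi$, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letter $c$ denotes a small positive constant which may decrease from line to line.

\section{The linearized flow}\label{sec2}

\subsection{The threshold profile}

We recall the following facts from \cite{W2}. The generalized kernel of $\cL$ is $\cK={\rm span}_\R\{iQ,\Lambda Q,ir^2Q,\rho\}$, where
$$L_-Q=0,\qquad L_+\Lambda Q=-2Q,\qquad L_-(r^2Q)=-4\Lambda Q,\qquad L_+\rho=r^2Q.$$
Let $P_d$ be the projection onto $\cK$ along $\{f:(f,ig)=0\text{ for all }g\in\cK\}$, and let $P_c=1-P_d$. These projections commute with $\cL$, and $(Hf,f)\sim\|f\|_{H^1}^2$ on the range of $P_c$.

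\begin{Lemma}[Radial spectrum]\label{spec}
For $\omega>0$, the system \eqref{sys} has no nonzero solution in $L^2$. For $\omega=1$ it has no nonzero bounded solution.
\end{Lemma}

The proof is in Appendix A. The solutions of \eqref{sys} which are smooth at the origin form a plane, and one linear condition removes the exponentially growing mode. Lemma \ref{spec} and the standard asymptotic theory of ODEs therefore give the solutions \eqref{asym} and their uniqueness. For $a\in\C$ we set
$$\Phi[a]=a\phi_1+\bar a\phi_2.$$
The function $\Phi[e^{-is}a]$ solves $\pa_sf=\cL f$. The $\Phi[a]$ are exactly the solutions of $\cL^2f=-f$ with $f,\cL f\in L^2_-$, and $P_d\Phi[a]=0$.

\subsection{A localized quadratic form}

The next lemma constructs the number of quanta $(\cN f,f)$ carried by a perturbation $f$. It differs from $\|f\|_{L^2}^2$ by a localized form.

\begin{Lemma}\label{number}
There is a symmetric real linear operator $\cB$, which commutes with conjugation and satisfies $\|e^{r/5}\cB f\|_{H^1}\lesssim\|f\|_-$, such that $\cN=1+\cB$ and $B(f)=(\cB f,f)$ have the following properties.

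{\rm (i)} $\cN=0$ on $\cK$, and $(\cB f,\cL f)=-(f,Wf)$. If $\omega\geq1$, $f,\cL f\in L^2_-$ and $\cL^2f=-\omega^2f$, then $\cN f=\omega^{-1}Hf$.

{\rm (ii)} The form $\cQ(f)=\|\nabla f\|_{L^2}^2-(Vf,f)-B(f)$ satisfies
$$\cQ(f)\geq c\|f\|_\cH^2-C\|P_df\|_-^2.$$

{\rm (iii)} $B(\Phi[a])+(R(\Phi[a]),\Lambda Q)=\pi|a|^2+\Re(c_1a^2)$ for some constant $c_1$.
\end{Lemma}

\begin{proof}
\step{1}{Construction} On $P_cH^1$ with the scalar product $(H\cdot,\cdot)$, the operator $\cL$ is skew adjoint. Its essential spectrum is $\{i\omega:|\omega|\geq1\}$ and it has no eigenvalue, so $|\cL|\geq1$. Let $\cN=H|\cL|^{-1}P_c$. It is symmetric, commutes with conjugation, vanishes on $\cK$, and satisfies $(\cN f,\cL f)=0$.

Let $\cR(p)=(p-\cL)^{-1}P_c$ and $\cR_0(p)=(p-\cL_0)^{-1}$. The spectral theorem gives $\cN=\frac i\pi\,{\rm p.v.}\int_\R\cR(p)\,dp$, and the same integral with $\cR_0$ is the identity. Since
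\begin{equation}\label{resid}
\cR=(P_c+\cR W)\cR_0=\cR_0(P_c+W\cR),
\end{equation}
we obtain
$$\cB=-P_d+\frac i\pi\int_\R\cR_0W(P_c+\cR W)\cR_0\,dp.$$
For real $p$, $\cR(p)$ is uniformly bounded on $L^2$. On spaces with weight $e^{kr}$, $|k|\leq1/5$, the operator $\cR_0(p)$ has norm $O(\langle p\rangle^{-1})$ on $L^2$ and $O(\langle p\rangle^{-1/2})$ from $L^2$ to $H^1$. This gives the bound on $\cB$. By \eqref{resid}, $\cR(p)$ extends to $L^2_-$. If $\cL^2f=-\omega^2f$ then $\cR(p)f=(p+\cL)f/(p^2+\omega^2)$, and (i) follows.

\step{2}{Coercivity} On $P_cH^1$ we have $\cQ(f)=(Hf,f)-(\cN f,f)\geq0$, because $|\cL|\geq1$. By density, $\cQ\geq0$ on $P_c\cH$. As $\cQ$ is a compact perturbation of $\|\cdot\|_\cH^2$, it is enough to exclude a null vector $f\in P_c\cH$. Such a vector solves $Hf=\cN f$, that is $\cL f=Jf$ with $J=-i\cN$. Now $J$ commutes with $\cL$ and $J^2=-P_c$. Hence $\cL^2f=-f$ and $f=\Phi[a]$. Since $\nabla\phi_1\notin L^2$, we get $a=0$.

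\step{3}{Proof of (iii)} By (i), $\cN\Phi[a]=a\phi_1-\bar a\phi_2$, so $\cB\Phi[a]=-2\bar a\phi_2$. The coefficient of $|a|^2$ in (iii) is therefore
$$\int\frac{\Lambda Q}{Q}\,U-2\int\phi_2^2,\qquad U=2Q^2(\phi_1^2+\phi_1\phi_2+\phi_2^2).$$
On the other hand, \eqref{sys} gives
$$\frac d{dr}\Big[r^2\big(\phi_1'^2+\phi_2'^2-2\phi_2^2+U\big)\Big]=2r\Big(\frac{\Lambda Q}Q\,U-2\phi_2^2\Big).$$
The bracket goes from $0$ to $1$, so the coefficient is $\pi$.
\end{proof}

\subsection{Local decay away from the thresholds}

For $0<\delta\leq1/10$, let $\Pi_\delta$ be the Fourier multiplier in the time variable with symbol
$$1-\chi\Big(\frac{\omega-1}\delta\Big)-\chi\Big(\frac{\omega+1}\delta\Big).$$
Note that $\Pi_{\delta/2}\Pi_\delta=\Pi_\delta$. Let $G_0(\tau)={\bf 1}_{\tau>0}e^{\tau\cL_0}$ and $G(\tau)={\bf 1}_{\tau>0}e^{\tau\cL}P_c$.

\begin{Lemma}\label{decay}
As operators from $L^2_+$ to $L^2_-$, the kernels $\Pi_\delta G_0(\tau)$ and $\Pi_\delta G(\tau)$ have norm $O(\delta^{-2}\langle\tau\rangle^{-2})$.
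\end{Lemma}

\begin{proof}
We first check, by Agmon's argument \cite{Ag}, that $\cR(p):L^2_+\to L^2_-$ is uniformly bounded for $\Re p>0$. This is clear for small $p$, and it follows from \eqref{resid} for large $p$. If it failed along a sequence $p_n\to i\omega$, then \eqref{resid} and compactness would give a nonzero complex solution of \eqref{sys} with frequency $|\omega|$. There are three cases.

If $|\omega|<1$, this solution is in $L^2$. If $|\omega|>1$, then $f_1$ is purely outgoing or purely incoming, and $f_2$ decays. The Wronskian of the solution with its conjugate vanishes, so the solution is again in $L^2$. If $|\omega|=1$, the free kernel in the first equation is $-\frac1{2\pi}\log|y-y'|+c_n+o(1)$ with $|c_n|\to\infty$. The limiting source then has integral zero, so the solution is bounded. Lemma \ref{spec} excludes all three cases.

Next, $\pa_p\cR=(P_c+\cR W)\pa_p\cR_0(P_c+W\cR)$. So for $j=1,2$, the derivative $\pa_p^j\cR$ obeys the same bounds as $\pa_p^j\cR_0$, namely $|p\mp i|^{-j}$ near $\pm i$ and $|p|^{-(1+j)/2}$ at infinity. Two integrations by parts in the inverse Fourier transform give the claim for $|\tau|\geq1$. For $|\tau|\leq1$ we use that $G$ is bounded on $H^1$, on $H^{-1}$ by duality, and hence on $L^2$. The free case is the same, up to a logarithm which $\delta^{-2}$ absorbs.
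\end{proof}

\section{Setting up the bootstrap}\label{sec3}

\subsection{Decomposition and variational trapping}

We write
\begin{equation}\label{dec}
u(x)=\frac{e^{i\gamma-ib|y|^2/4}}{\la}(Q+\e)(y),\qquad y=\frac x\la,
\end{equation}
and impose
\begin{equation}\label{orth}
(\e,r^2Q)=(\e,i\Lambda Q)=(\e,i\rho)=0.
\end{equation}
When $b$ and $\|\e\|_-$ are small, the implicit function theorem gives such a decomposition, with parameters which are $C^1$ along the flow. Under \eqref{orth} we have $P_d\e=(\e,Q)\tilde\rho$ for a fixed real function $\tilde\rho\in\cK$. We define
$$\te=e^{-ibr^2/4}\e,\qquad\tu(x)=\frac{e^{i\gamma}}\la\te\Big(\frac x\la\Big),\qquad\mu=\frac{\|\nabla Q\|_{L^2}}{\|\nabla\tu\|_{L^2}},\qquad\theta=\frac\la\mu=e^{-\ell},$$
and the {\it mass defect} of the inner bubble
$$\eta=B(\e)-2(\e,Q).$$

\begin{Lemma}[Variational trapping]\label{trap}
There is $\theta_*>0$ with the following property. Let $0<\alpha\leq\theta_*$, and let $u\in H^1$ be of the form \eqref{dec}, with \eqref{orth} true up to $O(\theta^3)$. Assume that
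$$|b|+\|\te\|_\cH\leq\theta_*,\qquad\eta\geq-\theta^{9/4},\qquad M(u)\leq2M_Q+\alpha,\qquad\mu^2E(u)\leq\alpha.$$
Then $\ell\gtrsim1/\alpha$, $M(u)\geq2M_Q-C\alpha$, $\mu^2|E(u)|\lesssim\alpha$, and for some $\vartheta\in\R$
\begin{equation}\label{size}
\begin{gathered}
\|\te\|_\cH\lesssim\theta,\qquad|\eta|+b^2+\|\e\|_-^2\lesssim\alpha\theta^2,\\
\|\tu-e^{i\vartheta}Q_\mu\|_{L^2}+\mu\|\nabla(\tu-e^{i\vartheta}Q_\mu)\|_{L^2}\lesssim\sqrt\alpha.
\end{gathered}
\end{equation}
\end{Lemma}

\begin{proof}
We scale to $\mu=1$ and set $d_0=|b|+\|\te\|_\cH\gtrsim\theta$. For $P=e^{-ibr^2/4}Q$ we have $2E(P)=c_0b^2$ and
$$E'(P)=e^{-ibr^2/4}\Big(-Q+ib\Lambda Q+\frac{b^2}4r^2Q\Big).$$
Expanding the energy and using \eqref{orth}, we get
\begin{equation}\label{energy}
2\la^2E(u)=\eta+c_0b^2+\cQ(\te)-\frac12\|\te\|_{L^4}^4+O(d_0^3).
\end{equation}
The mass of $\te$ is bounded, so $\|\te\|_{L^4}^4\lesssim\theta^2$. Also $\|P_d\te\|_-\lesssim|\eta|+d_0^2$. Lemma \ref{number}(ii) and the lower bound on $\eta$ then give $|\eta|+d_0^2\lesssim\theta^2$.

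Let $\e^\sharp$ be the continuous function equal to $\te$ for $r\leq\theta^{-1/2}$ and constant outside. Let $u^\sharp$ be the continuous function equal to $\tu$ for $r\geq\theta^{1/2}$ and constant inside. The form $\cQ(f)-\|\nabla f\|_{L^2}^2$ is bounded on $L^2_-$, and $\|\te-\e^\sharp\|_-\lesssim\theta^{10}$. Hence
$$\cQ(\te)=\theta^2\|\nabla u^\sharp\|_{L^2}^2+\cQ(\e^\sharp)+O(\theta^{10}).$$
Set $d_1^2=\theta^{-2}(|\eta|+b^2+\|\e^\sharp\|_\cH^2)$. We apply Lemma \ref{number}(ii) to $\e^\sharp$, and we use the logarithmic pointwise bound on $\tu$ in $r\leq\theta^{1/2}$. This gives
$$2E(u^\sharp)+cd_1^2\leq2E(u)+C\theta^{1/4},\qquad M(u^\sharp)=M(u)-M_Q+O(\theta^{1/4}),$$
and $\|\nabla u^\sharp\|_{L^2}^2=M_Q+O(d_1^2)$.

Put $\alpha'=\alpha+\theta^{1/4}$. By \eqref{GN}, the quantities $d_1^2$, $|E(u)|$, $|E(u^\sharp)|$ and $|M(u^\sharp)-M_Q|$ are all $O(\alpha')$. The variational characterization of $Q$ and the coercivity of $H$ then give $\|u^\sharp-e^{i\vartheta}Q\|_{H^1}^2\lesssim\alpha'$ for some $\vartheta$, and the same bound holds for $\tu$. At the radius $r=\theta$ we have both
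$$|\tu|\lesssim d_1\qquad\text{and}\qquad|\tu-e^{i\vartheta}Q|\lesssim\sqrt{\alpha'\ell}.$$
Thus $\alpha'\ell\gtrsim1$. Since $\theta^{1/4}\ell$ is small, $\alpha\ell\gtrsim1$ and $\alpha'\sim\alpha$.
\end{proof}

On any time interval where \eqref{size} holds for a solution, $\mu$ varies slowly:
\begin{equation}\label{slow}
\mu(t')=\mu(t)\big(1+O(\sqrt\alpha)\big)\qquad\text{for }|t-t'|\leq10\mu(t)^2.
\end{equation}
Indeed, scale to $\mu(t)=1$. As long as $\mu(t')\in[1/2,2]$, the integral $\int(1-\chi)|u(t')|^2$ has derivative $O(\sqrt\alpha)$, because $Q$ is real. It also equals $\int(1-\chi(\mu(t')r))Q^2+O(\sqrt\alpha)$, and the last integral has a positive derivative in $\mu$.

\subsection{Modulation equations}

Let $ds=dt/\la^2$ and
$$m_1=\frac{\la_s}\la+b,\qquad m_2=b_s+b^2-2bm_1,\qquad m_3=\gamma_s-1,\qquad\cM=m_1\Lambda+\frac i4m_2r^2-im_3.$$
Then
\begin{equation}\label{eqe}
\e_s=\cL_0\e+\cM\e+i|\e|^2\e+f,\qquad f=W\e+n,\qquad n=\cM Q+iR(\e).
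\end{equation}
In the original variables this reads
\begin{equation}\label{equ}
\tu_t=i\Delta\tu+iF+{\bf f},\qquad F=|\tu|^2\tu,\qquad{\bf f}=\frac{e^{i\gamma-ib|y|^2/4}}{\la^3}f(s,y).
\end{equation}
We differentiate \eqref{orth} and use \eqref{size}. We find $m_j=O(\theta^2)$ and, up to errors $O(\theta^3)$,
\begin{equation}\label{mod}
\begin{gathered}
4c_0m_1=(iR(\e),r^2Q),\qquad c_0m_2=-\eta+B(\e)+(R(\e),\Lambda Q),\\
(Q,\rho)m_3=\tfrac14(r^2Q,\rho)m_2+(R(\e),\rho).
\end{gathered}
\end{equation}

Next, $\eta_s=2(\cB\e,\e_s)-2(\e_s,Q)$. The terms containing $\cM Q$ and $(\cM\e,Q)$ cancel, because $\cM$ is skew and $\cN\cM Q=0$. The quadratic terms cancel by Lemma \ref{number}(i), because $(\e,W\e)=-(iR(\e),Q)$. Finally $(i|\e|^2\e,Q)=-(\e,iR(\e))$. Hence
\begin{equation}\label{eqeta}
\eta_s=\cC(\e)+\cD,\qquad\cC(\e)=2(\cN\e,iR(\e)),\qquad\cD=2(\cB\e,\cM\e+i|\e|^2\e).
\end{equation}
In particular $\eta_s=O(\theta^3)$.

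\subsection{Initial data}

Let $A$ be a large universal constant and let $\alpha$ be small. We denote by $K_0$ the Macdonald function and by $\gamma_E$ Euler's constant. Set $\la_0=e^{-A/\alpha}$, $Q^\alpha=(1+\frac\alpha{4M_Q})Q$, and
$$q_0=\frac{Q^\alpha(0)}{A/\alpha+c_\phi+\log2-\gamma_E},\qquad p_0=\frac{\la_0^2q_0^2}2\big(B(\Phi[1])-\pi\big).$$
Define
$$v_0(s,x)=Q^\alpha+q_0\Big[\phi_1\Big(\frac x{\la_0}\Big)-\log\frac r{\la_0}-c_\phi-K_0(r)+e^{2is}\phi_2\Big(\frac x{\la_0}\Big)\Big]+\frac{p_0}{\la_0}\tilde\rho\Big(\frac x{\la_0}\Big).$$
We let $\mathcal O_\alpha$ be the open ball of $H^2_{\rm rad}$ with center $Q_{\la_0}+v_0(0)$ and radius $\la_0^{10}$.

The choice of $q_0$ ensures that, in $L^2_-$,
$$\la_0e^{-is}v_0(s,\la_0y)=\Phi[\la_0q_0e^{-is}]+p_0e^{-is}\tilde\rho+O(\la_0^{5/2}).$$
Each $u_0\in\mathcal O_\alpha$ therefore has a decomposition \eqref{dec}, \eqref{orth} with
$$|\la/\la_0-1|+|b|+|\gamma|+|\eta-\pi\la_0^2q_0^2|\lesssim\la_0^{5/2},\qquad\|\tu(0)-v_0(0)\|_{H^j}\lesssim\la_0^{5/2-j}$$
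for $0\leq j\leq2$. Moreover $v_0(0)-Q^\alpha$ is $O(\alpha/A)$ in $L^2$ and $O(\sqrt{\alpha/A})$ in $H^1$. With \eqref{energy}, this gives
$$M(u_0)=2M_Q+\frac\alpha2+O\Big(\alpha^2+\frac\alpha A\Big),\qquad E(u_0)=-\frac\alpha4+O\Big(\alpha^2+\frac\alpha A\Big).$$
We fix $A$ so that $2M_Q<M(u_0)<2M_Q+\alpha$ and $E(u_0)<-\alpha/8$. Lemma \ref{trap} then gives $\mu(t)\lesssim1$ whenever it applies. By inspection,
\begin{equation}\label{data}
\varrho\|\nabla u_0\|_{L^2(r\geq\varrho)}+\varrho^2\|\nabla^2u_0\|_{L^2(r\geq\varrho)}\lesssim1\qquad\text{for }0<\varrho\lesssim1.
\end{equation}

To treat early times like all others, we give the solution an {\it artificial past}. For $t<0$ we freeze $\la,b,\mu,\eta$ at their initial values and set
$$s=t/\la^2,\qquad\gamma=\gamma(0)+s,\qquad\tu(t)=v_0(s)+e^{it\Delta}\big(\tu(0)-v_0(0)\big).$$
We define $\e$ from $\tu$ as before. At these times \eqref{size} holds, $m_j=O(\theta^2)$, and $\e=\Phi[\la_0q_0e^{-is}]+O(\theta^2)$ in $L^2_-$. By \eqref{sys}, equation \eqref{equ} also holds, now with $F=-\Delta Q^\alpha+q_0K_0$ and with $f=W\e+n$ for some $n$. So at all times, real or artificial,
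\begin{equation}\label{nsize}
\|f\|_+\lesssim\theta,\qquad\|n\|_++\|P_d\e\|_-\lesssim\theta^2.
\end{equation}

\begin{Prop}[Bootstrap]\label{boot}
There are universal constants $\sigma\in(0,1)$ and $K>0$ such that the following holds for $\alpha$ small and $u_0\in\mathcal O_\alpha$. Assume that for all $t\in[0,t_1]$ the decomposition \eqref{dec}, \eqref{orth} holds, with $|b|+\|\te\|_\cH\leq\theta_*$, $\eta\geq0$, and
\begin{equation}\label{holder}
|\log\la(t)-\log\la(t')|\leq K\Big(\frac{t-t'}{\mu(t)^2}\Big)^\sigma\qquad\text{for }t-6\mu(t)^2\leq t'\leq t.
\end{equation}
Then for all $t\in[0,t_1]$, \eqref{holder} holds with $K/2$, and
\begin{equation}\label{slave}
\eta=\pi\big(Q(0)^2+O(\alpha^{1/3})\big)\theta^2/\ell^2.
\end{equation}
Moreover, for $0\leq t'\leq t\leq t_1$ with $t-t'\leq\mu(t)^2/2$,
\begin{equation}\label{increment}
\log\frac{\eta(t')}{\eta(t)}=\frac{\Gamma^2Q(0)^2}{\pi^2}\big(1+O(\alpha^{1/3})\big)\frac{t-t'}{\mu(t)^2\ell(t)^2}+O(\theta(t)^c).
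\end{equation}
\end{Prop}

\section{Proof of the bootstrap}\label{sec4}

Fix a time in $[0,t_1]$. After translation and scaling, it becomes $t=s=0$, with $\mu(0)=1$. The initial time of the solution becomes $\ti\leq0$, and earlier times are artificial. In this section $\theta=\la(0)$ and $\ell=|\log\theta|$ are fixed numbers.

Constants may depend on $K$ unless they are called {\it absolute}, and $\alpha$ is small in terms of $K$. All exponents are independent of $K$. The exponent $\sigma$ is not used before Lemma \ref{qholder}, where it is chosen.

Since $\eta_s=O(\theta^3)$, a continuity argument shows that the solution exists and satisfies the hypotheses of Lemma \ref{trap} up to $s=2\theta^{-1/2}$. Let $t_+$ be the corresponding time, and let $I=[-5,t_+]$. By \eqref{holder} and \eqref{slow}, on $I$ we have $\la\sim\theta$ and $\mu=1+O(\sqrt\alpha)$. Moreover $\|\tu\|_{H^1}$ is bounded by an absolute constant, and $\|{\bf f}\|_{L^1}\lesssim\sqrt\alpha$.

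\subsection{Regular part of the outer field}

Let $z$ solve $z_t=i\Delta z+iF$ with $z(-5)=\tu(-5)$.

\begin{Lemma}\label{regular}
For each $N\geq1$ we can write $z=z^\flat+z^\sharp$ on $[-4,t_+]\times\{r\leq1\}$ with
$$|\pa_t^j\nabla^kz^\flat|\lesssim_{j,k}N^{2j+k},\qquad\|z^\sharp\|_{L^\infty_{t,x}}\lesssim N^{-1/5},\qquad\|z^\sharp\|_{L^2_tL^\infty_x}\lesssim N^{-6/5}.$$
The constants are absolute. In particular $z$ is bounded in $C^{1/11}$ on this set. Moreover $|z(t,0)|=Q(0)+O(\alpha^{1/3})$ for $t\in[-4,t_+]$.
\end{Lemma}

\begin{proof}
In steps 1 and 2 we assume $\ti\leq-5$ and work on $[\ti,-5]$.

\step{1}{Incoming waves} For $0<\varrho\leq2$ let
$$\Theta=\varrho^{-1}+\sup_t\|\nabla u(t)\|_{L^2(r\geq\varrho/8)},\qquad v=\big(1-\chi(8r/\varrho)\big)r^{1/2}u.$$
We view $v$ as a function on the line, equal to zero for $r\leq0$. It solves $v_t=iv_{rr}+g$, where $g$ is the sum of $i(\frac1{4r^2}+|u|^2)v$ and a commutator supported in $r\leq\varrho/4$. We have $\|v\|_{L^\infty}^2+\|v_r\|_{L^2}\lesssim\Theta$. Hence $\|g\|_{L^2}\lesssim\Theta/\varrho$ and, for $\varrho'>\varrho/4$,
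$$\|g_r\|_{L^1(r\geq\varrho')}+\frac1{\varrho'}\|g\|_{L^1(r\geq\varrho')}\lesssim\frac{\Theta^{3/2}}{\varrho'}.$$

Let $P_N^\pm$ be smooth dyadic projections to the frequencies $\pm[N/2,2N]$, with $N\geq1/\varrho$. We claim that, for $j=0,1,2$,
\begin{equation}\label{incoming}
\big\|\pa_r^jP_N^-\big(v(t)-e^{i(t-\ti)\pa_r^2}v(\ti)\big)\big\|_{L^2(r\geq\varrho/2)}\lesssim N^{j-7/4}\Theta^{3/2}\varrho^{-1/4}.
\end{equation}
In Duhamel's formula, split $g(t-\tau)$ smoothly into a part supported in $r\leq\varrho_\tau$ and a part supported in $r\geq\frac78\varrho_\tau$, where $\varrho_\tau=\varrho/3+N\tau/4$.

For the first part, the phase in the kernel of $P_N^-e^{i\tau\pa_r^2}$ has derivative at least $c(\varrho+N\tau)$. Its contribution is therefore at most
$$CN^j\int_0^\infty(N\varrho+N^2\tau)^{-9}\frac\Theta\varrho\,d\tau\lesssim N^{j-1}\Theta(N\varrho)^{-9}.$$
For the second part, the one dimensional Strichartz estimate with dual norm $L^{4/3}_tL^1_r$ gives the bound
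$$CN^{j-1}\Theta^{3/2}\|\varrho_\tau^{-1}\|_{L^{4/3}_\tau}\lesssim N^{j-7/4}\Theta^{3/2}\varrho^{-1/4}.$$
Since $\Theta\varrho\geq1$ and $N\varrho\geq1$, this proves \eqref{incoming}. By time reversal, the same bound holds for $P_N^+$, with $\ti$ replaced by $-5$.

\step{2}{Exterior energy} At both end points of the time interval, $\|v_r\|_{L^2}\lesssim1/\varrho$. This follows from \eqref{data} and \eqref{size}. We bound the frequencies below $\Theta^{6/7}\varrho^{-1/7}$ by the mass, and the others by step 1. For $Y(\varrho)=1+\varrho\sup_t\|\nabla u(t)\|_{L^2(r\geq\varrho)}$ we obtain
$$Y(\varrho)\lesssim1+Y(\varrho/8)^{6/7}.$$
As $Y$ is bounded on $(0,2]$, it is bounded by an absolute constant.

Now take $\varrho=1$ in \eqref{incoming} and use \eqref{data} again. We find that the part of $v(-5)$ with frequencies below $-1$ is bounded in $H^{5/4}(r\geq1)$. Hence $\tu(-5)$ is the sum of three terms:
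\begin{itemize}
\item a function bounded in $H^1$ and supported in $r\leq4$;
\item a function bounded in $H^{5/4}(\R^2)$;
\item $(1-\chi(r/2))r^{-1/2}v^+$, where $v^+$ is bounded in $L^2(\R)$ and has frequencies in $[-2,\infty)$.
\end{itemize}
If $\ti>-5$, the same conclusion, with $v^+=0$, follows from the formula for the artificial past.

\step{3}{Smoothing} The free evolutions of the first and third terms have bounded derivatives of all orders for $1\leq t+5\leq6$ and $|x|\leq2$. For the first term this is read on the kernel. For the third, with $\tau=t+5$, we pair $v^+$ with
$$e^{ir^2/4\tau}J_0(r|x|/2\tau)\,r^{1/2}\big(1-\chi(r/2)\big)$$
or with one of its derivatives in $(\tau,x)$. At the frequency $\xi\geq-2$ of $v^+$, the phase $r^2/4\tau+\xi r$ is non stationary outside a bounded set of $(r,\xi)$. So the pairing is bounded. We put these two terms in $z^\flat$.

Call $z'$ the rest of $z$. By the radial Sobolev inequality, or by inspection at artificial times,
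$$\|F\|_{L^2\cap L^4}+\|r^{3/4}\nabla F\|_{L^2}\lesssim1.$$
We use the dual form of the estimate $\||x|^{-3/4}|\nabla|^{1/4}e^{it\Delta}g\|_{L^2(\R\times\R^2)}\lesssim\|g\|_{L^2}$ of \cite{KY}, together with the Christ--Kiselev lemma \cite{CK}. It follows that $z'$ is bounded in $L^k_tW^{5/4,l}_x$ for every admissible pair $(k,l)$ with $k>2$.

By Bernstein's inequality, the Littlewood--Paley piece $z'_{N'}$ is $O(N'^{-1/5})$ in $L^\infty_{t,x}$ and $O(N'^{-6/5})$ in $L^2_tL^\infty_x$. We add to $z^\flat$ the mollification of $z'_{\leq N}$ at the time scale $N^{-2}$. For $N'\leq N$, the mollification error is at most $N^{-2}\|\pa_tz'_{N'}\|$ in either norm, and
$$\|\pa_tz'_{N'}\|\lesssim N'^2\|z'_{N'}\|+N'^{1/2}.$$
Summing over $N'$ gives the stated bounds.

\step{4}{Value at the origin} Let $g$ be a bump function of integral one and width $\varrho=\alpha^6$. We have $\|e^{i\tau\Delta}g\|_{L^\infty}\lesssim\min(\varrho^{-2},|\tau|^{-1})$ and $\|{\bf f}\|_{L^1}\lesssim\sqrt\alpha$. So $|\int(\tu-z)g|\lesssim\sqrt\alpha\,|\log\alpha|$. By \eqref{size}, the same bound holds for $\int(\tu-e^{i\vartheta}Q)g$. The H\"older bound on $z$ gives the result.
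\end{proof}

\subsection{Fast part of the inner field}

Let $\delta=\theta^\kappa$, where $\kappa>0$ is a small universal constant, and let $\Pi=\Pi_\delta$. We extend $\e$, $f$ and $n$ by zero outside $I$, and we filter in the variable $s$:
$$h=\Pi\e,\qquad\e^\flat=\e-h=e^{-is}A_1+e^{is}A_2.$$
Here $A_1$ and $A_2$ have time frequencies in $[-2\delta,2\delta]$, so $\|\pa_sA_j\|_-\lesssim\delta\theta$. On a set of times, we write $\|\cdot\|_*$ for the norm of $L^\infty_sL^2_-\cap L^2_sL^2_-$.

\begin{Lemma}\label{fast}
On the set $\{t\geq-3,\ s\leq\frac12\theta^{-1/2}\}$,
\begin{equation}\label{hform}
\big\|h-(\Pi_{\delta/2}G)*\Pi n-\Pi P_d\e\big\|_*\lesssim\theta^{9/8}.
\end{equation}
In particular $\|h\|_{L^\infty_sL^2_-}\lesssim\theta^{9/8}$ and $\|h\|_{L^2_sL^2_-}\lesssim\delta^{-2}\theta$ on this set.
\end{Lemma}

\begin{proof}
\step{1}{The free propagator in the inner frame} For a function $g(t,x)$, let $[g](s,y)=\la e^{-i\gamma+ib|y|^2/4}g(t,\la y)$. Primes denote values at the time $s'<s$, and $\tau=s-s'$. By \eqref{equ},
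\begin{equation}\label{duh}
\e(s)=[z](s)+\int_{s'<s}U(s,s')f(s')\,ds'.
\end{equation}
The explicit free kernel gives
\begin{equation}\label{U}
U(s,s')=e^{-i(\gamma-\gamma')}e^{i\beta_1r^2/4}e^{i\tilde\tau\Delta}e^{i\beta_2r^2/4},
\end{equation}
where
$$\tilde\tau=\frac{t-t'}{\la\la'},\qquad\beta_1=\frac{\la/\la'-1}{\tilde\tau}+b,\qquad\beta_2=\frac{\la'/\la-1}{\tilde\tau}-b'.$$
On $I$ we have $\tilde\tau\sim\tau$ and $\beta_j=O(\theta)$. Since $m_j=O(\theta^2)$, for $|\tau'|\leq1/\theta$ we have
\begin{equation}\label{taylor}
\begin{aligned}
\la(s+\tau')&=\la\big(1-b\tau'+O(\theta^2|\tau'|\langle\tau'\rangle)\big),\\
t(s+\tau')&=t+\la^2\big(\tau'-b\tau'^2+O(\theta^2\tau'^2\langle\tau'\rangle)\big),\\
b(s+\tau')&=b+O(\theta^2|\tau'|),\qquad\gamma(s+\tau')=\gamma+\tau'+O(\theta^2|\tau'|).
\end{aligned}
\end{equation}
For $\tau\leq1/\theta$ the terms linear in $b$ therefore cancel in \eqref{U}:
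$$\beta_j=O(\theta^2\langle\tau\rangle),\qquad\tilde\tau=\tau+O(\theta^2\tau^2\langle\tau\rangle).$$
From $L^2_+$ to $L^2_-$, the operator $\Delta e^{i\tau\Delta}$ has norm $O(\tau^{-2})$. Hence
\begin{equation}\label{UG}
\|U(s,s')-G_0(\tau)\|_{L^2_+\to L^2_-}\lesssim\theta^2\langle\tau\rangle^C\qquad\text{for }\tau\leq1/\theta.
\end{equation}

\step{2}{The incoming part} Let $e=\Pi(\e-G_0*f)$. Everywhere $\|e\|_-\lesssim\theta\ell$. We claim that
\begin{equation}\label{eest}
\|e\|_*\lesssim\delta^{-C}\theta^{6/5}\qquad\text{on }\{t\geq-7/2,\ s\leq\theta^{-1/2}\},
\end{equation}
with $C$ independent of $\kappa$. The kernel of $1-\Pi$ is $O_j(\delta\langle\delta\tau'\rangle^{-j})$ for every $j$. So only the times $s+\tau'$ with $|\tau'|\leq\delta^{-3/2}$ matter. Also, $\Pi$ annihilates $e^{-i\tau'}$ times any polynomial in $\tau'$.

Apply Lemma \ref{regular} with $N=\delta/\theta$. Then $\|[z^\sharp]\|_*\lesssim\delta^{-6/5}\theta^{6/5}$; the region $|y|\geq1/\la$ is negligible. For $z^\flat$ we use \eqref{taylor} and Taylor's formula at order $k$. They show that $[z^\flat](s+\tau')$ is $e^{-i\tau'}$ times a polynomial in $\tau'$, up to an error
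$$\theta\big(\theta^2\langle\tau'\rangle^3+(\delta^2|\tau'|)^k\big)\langle y\rangle^{C_k}.$$
Choosing $k$ with $\delta^{k/2}\leq\theta^2$, we get $\|\Pi[z^\flat]\|_-\lesssim\delta^{-5}\theta^3$.

In the two Duhamel integrals, the parts with the factor $\chi(\delta^2\tau)$ differ by $O(\delta^{-C}\theta^3)$, by \eqref{UG}. For the remaining parts, fix $s'$ and consider the integral kernel of $(1-\chi(\delta^2\tau))U(s,s')$ as a function of $s$. Here $\tau\gtrsim\delta^{-2}$, so the same Taylor expansion applies to the explicit kernel. The error is $\delta^{-5}\theta^2\tau^{-1}\langle y\rangle^{C_k}\langle y'\rangle^{C_k}$, and likewise for $G_0$. After applying $\Pi$, these parts contribute $O(\delta^{-5}\theta^3\ell)$. Since $I$ has length $O(\theta^{-2})$ in the variable $s$, \eqref{eest} follows.

\step{3}{Conclusion} The function $\psi=\Pi(G_0*f)=h-e$ tends to zero in $L^2$ as $s\to-\infty$. It solves
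$$\psi_s=\cL_0\psi+Wh+\Pi n=\cL\psi+We+\Pi n.$$
As $\Pi_{\delta/2}\Pi=\Pi$, we get $P_c\psi=(\Pi_{\delta/2}G)*(We+\Pi n)$. Moreover $h=P_c\psi+P_ce+\Pi P_d\e$.

We now apply Lemma \ref{decay}. The times not covered by \eqref{eest} are at distance at least $\frac12\theta^{-1/2}$, and they contribute $O(\delta^{-2}\ell\theta^{5/4})$ to the norm $\|\cdot\|_*$. This gives \eqref{hform} for $\kappa$ small. The last two bounds follow from \eqref{nsize}.
\end{proof}

\subsection{Matching the two fields}

Let $S_1=Q^2(2A_1+\bar A_2)$ and $S_2=Q^2(2A_2+\bar A_1)$, and define
$$a=-\frac{e^{-is}}{2\pi}\int S_1,\qquad q=\frac{e^{i\gamma}}\la\,a,\qquad\xi=\log\frac\la\theta,\qquad\nu=\frac{\delta^{1/2}}{\theta^2}.$$
Then $|q|\lesssim\sqrt\alpha$ and $|\pa_s(e^{is}a)|\lesssim\delta\theta$. We set $q=0$ for $t<-3$. For a constant $c_*\in\C$, we consider the causal operator
$$D(\pa_t)g=\Big(\ell+c_*-\frac12\log\nu\Big)g+\frac12\int_0^\infty\frac{1-e^{-\nu\tau}}\tau\,g(t-\tau)\,d\tau.$$
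Its Laplace symbol satisfies
\begin{equation}\label{D}
D(p)=\ell+c_*+\frac12\log\Big(\frac1p+\frac1\nu\Big),\qquad\Re D(p)\geq\frac{\kappa\ell}5\quad\text{for }\Re p\geq0.
\end{equation}

\begin{Lemma}[Matching]\label{matching}
For a universal $c_*$ and for $t\in[-2,0]$,
\begin{equation}\label{BC}
\|\e^\flat-\Phi[a]\|_-\lesssim\theta^{1+c},\qquad D(\pa_t)q=\xi q+\zeta+O(\theta^c).
\end{equation}
Here $\zeta$ is bounded in $C^{1/11}$ by an absolute constant, and $|\zeta|=Q(0)+O(\alpha^{1/3})$.
\end{Lemma}

\begin{proof}
For $t\geq-5/2$, the field $\int_{-5}^{-3}e^{i(t-t')\Delta}{\bf f}\,dt'$ and its derivatives are $O(\sqrt\alpha)$ on $r\leq1$. Let $\zeta(t)$ be the value at $x=0$ of the sum of this field and $z$. In \eqref{duh}, these two terms contribute $\la e^{-i\gamma}\zeta+O(\theta^{1+c})$. All errors in this proof are measured in $L^2_-$.

For $t'\geq-3$, Lemma \ref{fast} gives $f=ie^{-is}S_1+ie^{is}S_2+O(\theta^{9/8})$ in $L^2_+$. We split the remaining integral in \eqref{duh} with the factor $e^{-\nu(t-t')}$, and we set $d=\nu\la^2\sim\delta^{1/2}$.

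In the damped part we may replace $e^{-\nu(t-t')}U$ by $e^{-d\tau}G_0$, by \eqref{UG}. We may also freeze $S_j$ at the time $s$, at a cost $\theta\delta/d$. The result is
$$e^{-is}(-\Delta-id)^{-1}S_1+e^{is}(2-\Delta-id)^{-1}S_2.$$
By the expansion of $K_0$ at the origin, this equals
$$-\frac{e^{-is}}{2\pi}\log|\cdot|*S_1+\Big(\frac12\log d-c_2\Big)a+e^{is}(2-\Delta)^{-1}S_2+O(\theta^{1+c}),$$
with a universal $c_2\in\C$.

In the undamped part, we replace the kernel of $U$ by its value $e^{-i(\gamma-\gamma')}/(4\pi i\tilde\tau)$ at $y=y'=0$. By \eqref{U}, the error is at most
$$C\theta d+C\theta\int_1^{C\theta^{-2}}\min(d\tau,1)\Big(\frac1{\tau^2}+\frac\theta\tau\Big)d\tau\lesssim\theta^{1+c}.$$
The term containing $S_2$ has the non stationary phase $\gamma'+s'$. An integration by parts bounds it by $\theta(d+\delta\ell)$. The term containing $S_1$ equals
$$-\frac{\la e^{-i\gamma}}2\int_{-3}^t\frac{1-e^{-\nu(t-t')}}{t-t'}\,q(t')\,dt'.$$

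Define $k(s)$ by
$$e^{-is}k=\Big(\frac12\log d-c_2\Big)a+\la e^{-i\gamma}\Big(\zeta-\frac12\int_{-3}^t\frac{1-e^{-\nu(t-t')}}{t-t'}\,q(t')\,dt'\Big).$$
Over a time interval of length $2$ in $s$, the functions $k$, $A_1$ and $A_2$ vary by $O(\theta^{1+c})$. Comparing \eqref{duh} at the times $s$ and $s-\pi/2$ separates the two harmonics:
$$A_1+\frac1{2\pi}\log|\cdot|*S_1-k=O(\theta^{1+c}),\qquad\bar A_2-(2-\Delta)^{-1}\bar S_2=O(\theta^{1+c}).$$
The left hand sides define a Fredholm operator acting on $(A_1,\bar A_2,k)\in L^2_-\times L^2_-\times\C$. By Lemma \ref{spec}, its kernel is spanned by $(\phi_1,\phi_2,c_\phi)$. Since $\int Q^2(2\phi_1+\phi_2)=-2\pi$, we conclude that
$$(A_1,\bar A_2,k)=e^{is}a\,(\phi_1,\phi_2,c_\phi)+O(\theta^{1+c}).$$
The first two components give the first claim. The third gives the second claim with $c_*=c_\phi+c_2$, because $-\frac12\log d=\ell-\frac12\log\nu-\xi$.
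\end{proof}

\subsection{The laws of $\eta$ and $\la$}

Let $\beta=-b/\la$, so that $\beta=O(1)$ and $\la_t=\beta+O(\theta)$.

\begin{Lemma}\label{laws}
For $-2\leq t'\leq t\leq0$,
\begin{equation}\label{force}
c_0\big(\beta(t)-\beta(t')\big)=\int_{t'}^t\Big(\frac\eta{\la^3}-\frac{\pi|q|^2}\la\Big)+O\big(\theta^{c-1}(t-t')+\theta\big).
\end{equation}
If also $t'\geq\max(-1,\ti)$, then
\begin{equation}\label{fgr}
\eta(t)-\eta(t')=-\frac{\Gamma^2}\pi\int_{t'}^t\la^2|q|^4+O(\theta^{2+c}).
\end{equation}
\end{Lemma}

\begin{proof}
The functions $\e$, $\e^\flat$, $h$ and their images under $\cB$ are pointwise $O(\theta(1+|\log r|))$. So in the localized multilinear expressions below, any factor may be estimated by $\theta\ell$, up to an error $\theta^{10}$. Since $\pa_s(e^{is}a)=O(\delta\theta)$, a monomial $a^j\bar a^k$ with $j\neq k$ gains a factor $\delta$ when integrated in $s$, up to boundary terms.

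\step{1}{Proof of \eqref{force}} We have $\beta_t=-(m_2+bm_1)/\la^3$. By \eqref{mod}, Lemma \ref{fast}, \eqref{BC} and Lemma \ref{number}(iii),
$$c_0m_2=-\eta+\pi|a|^2+\Re(c_1a^2)+O(\theta^{2+c}).$$
Integration gives \eqref{force} for $t'\geq\ti$. At artificial times, $\beta$ is constant and $\eta=\pi|a|^2+O(\theta^{2+c})$, so \eqref{force} holds there too.

\step{2}{Second order expansion of $h$} We return to \eqref{hform}. At real times $P_cn=P_ciR(\e)$, because $\cM Q\in\cK$, and $P_d\e=\frac12(B(\e)-\eta)\tilde\rho$. By Lemma \ref{decay}, the artificial times contribute $O(\delta^{-2}\theta^2)$ in $L^2_sL^2_-$. Replacing $\e$ by $\e^\flat$ in $R$ and $B$ costs $O(\delta^{-4}\ell\theta^2)$ in the same norm. Also $\Pi\eta=\eta+O(\theta^3/\delta)$.

Now $R(\e^\flat)$ and $B(\e^\flat)$ have time frequencies within $4\delta$ of $\{0,\pm2\}$. On such functions, $\Pi$ acts as the identity and $\Pi_{\delta/2}G$ acts as the fixed kernel $\Pi_{1/10}G$. Moreover
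$$\e^\flat(s-\tau)=\Phi[e^{i\tau}a(s)]+O\big(\theta^{1+c}+\theta\min(\delta|\tau|,1)\big).$$
We obtain, on $\max(-1,\ti)\leq t\leq0$,
\begin{equation}\label{h2}
\|h-h_2\|_{L^2_sL^2_-}\lesssim\theta^{1+c},\qquad h_2=\Psi[a]+\tfrac12\big(B(\Phi[a])-\eta\big)\tilde\rho,
\end{equation}
where
$$\Psi[a]=\int(\Pi_{1/10}G)(\tau)\,iR(\Phi[e^{i\tau}a])\,d\tau.$$
In particular $\|h\|_{L^2_sL^2_-}\lesssim\theta$.

\step{3}{Reduction to a mean value} In \eqref{eqeta}, we expand
$$\cC(\e)=\cC(\e^\flat)+\cC'(\e^\flat)h+O(\theta\ell\|h\|_-^2+\theta^{10}).$$
The function $\cC(\e^\flat)$ is $O(\theta^3)$ and has no time frequency in $(-\frac12,\frac12)$. Its integral over any interval is therefore $O(\theta^3)$. The last term contributes $O(\ell\theta^3)$.

By \eqref{BC} and \eqref{h2}, up to a total error $O(\theta^{2+c})$ we may replace $\cC'(\e^\flat)h$ by $\cC'(\Phi[a])h_2$. With the same error, we may evaluate $\cD$ and \eqref{mod} at $\e=\Phi[a]$. The resulting expression is a polynomial in $(a,\bar a,\eta)$, and only its mean over the phase of $a$ contributes. So we may compute this mean along $a=|a|e^{-is}$, with $|a|$ and $\eta$ constant.

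\step{4}{The Fermi golden rule} Call $g(s)$ reversible if $g(-s)=\bar g(s)$. The function $\Phi=\Phi[a]$ is reversible, and so is the second term of $h_2$. Along $\Phi$, the parameter $m_1$ is odd in $s$, while $m_2$ and $m_3$ are even. Both $\cC$ and $\cD$ change sign under $(\e,m_1)\mapsto(\bar\e,-m_1)$. Hence $\cD$ has mean zero, and only the antireversible part $\Psi^o$ of $\Psi[a]$ contributes to the mean of $\cC'(\Phi)h_2$.

By homogeneity we take $|a|=1$. The zero harmonic of $\Psi[a]$ is reversible. The other harmonics are $e^{-2is}\psi_1+e^{2is}\bar\psi_2$. Here $(\psi_1,\psi_2)$ is the outgoing solution of \eqref{sys} with $\omega=2$ and with the added sources
$$T_1=Q(\phi_1^2+2\phi_1\phi_2),\qquad T_2=Q(\phi_2^2+2\phi_1\phi_2).$$
The projection $P_c$ changes these sources by real terms orthogonal to $(g_1,g_2)$. If $\psi_1\sim c_3r^{-1/2}e^{i(r+r_0)}$ at infinity, Green's formula gives
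$$\Gamma=\int(T_1g_1+T_2g_2)=-2\pi ic_3.$$
As $(\Im\psi_1,\Im\psi_2)$ solves the homogeneous system, it equals $\frac\Gamma{2\pi}(g_1,g_2)$. Therefore
$$\Psi^o=\frac{i\Gamma}{2\pi}\big(e^{-2is}g_1-e^{2is}g_2\big).$$

For $k\in\R$, let $g=\Phi+k\Psi^o$. Lemma \ref{number}(i) gives $\cN g=i\Phi_s+\frac k2i\Psi^o_s$. Thus
$$\cC(g)=2(g_s,R(g))-k(\Psi_s^o,R(g)).$$
The first term has mean zero, since $R$ is a gradient. So the mean of $\cC'(\Phi)\Psi^o$ is the mean of $-(\Psi^o_s,R(\Phi))$, which is $-\Gamma^2/\pi$. Since $|a|^4ds=\la^2|q|^4dt$, this proves \eqref{fgr}.
\end{proof}

\subsection{Damping of the oscillations of $\la$}

We now fix $c\leq1/11$ for which Lemmas \ref{matching} and \ref{laws} hold, and we set $\sigma=c/50$. Let $\varpi(t)$ be smooth, equal to $0$ for $t\leq-3/2$ and to $1$ for $t\geq-1$. H\"older norms are taken on $(-\infty,0]$.

\begin{Lemma}\label{qholder}
We have $\|\varpi q\|_{C^\sigma}\leq C/\ell$ with an absolute constant. On $[-1,0]$, we have $\ell|q|=Q(0)+O(\alpha^{1/3})$.
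\end{Lemma}

\begin{proof}
By \eqref{BC},
\begin{equation}\label{BC2}
D(\pa_t)(\varpi q)=\xi\varpi q+\zeta_1+e_0,\qquad\zeta_1=\varpi\zeta+[D(\pa_t),\varpi]q,\qquad|e_0|\lesssim\theta^c.
\end{equation}
All these terms vanish for $t\leq-3/2$. The commutator has Lipschitz norm $O(\sqrt\alpha)$. So $\zeta_1$ is bounded in $C^{1/11}$ by an absolute constant. Since $|q_t|+|\xi_t|\lesssim\theta^{-2}$, the equation shows that $e_0$ is $O(\theta^{-3})$ in $C^{1/11}$. By interpolation, $\|e_0\|_{C^\sigma}\leq1$.

By \eqref{D}, $1/D(1+i\omega)$ is a symbol of order zero with seminorms $O(1/\ell)$. It thus acts on $C^\sigma(\R)$ with norm $O(1/\ell)$. It is also causal. After conjugating by $e^{-t}$ and using \eqref{holder}, we get
$$\|\varpi q\|_{C^\sigma}\leq\frac C\ell\big(1+K\|\varpi q\|_{C^\sigma}\big).$$
This gives the first claim. For $g$ supported in $t\geq-3/2$, the formula defining $D$ gives $D(\pa_t)g=\ell g+O(\|g\|_{C^\sigma})$. The second claim then follows from \eqref{BC2}.
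\end{proof}

Let $j=\eta/(\pi\la^2|q|^2)$. By \eqref{fgr}, and since $\eta$ is constant at artificial times,
\begin{equation}\label{etavar}
|\eta(t)-\eta(t')|\lesssim\theta^2\big(\ell^{-4}|t-t'|+\theta^c\big)\qquad\text{on }[-1,0].
\end{equation}
Take $t\in[-1/2,0]$ and $\theta\leq\tau\leq\theta^{1/2}$, and average \eqref{force} over $[t-\tau,t]$. We obtain
\begin{equation}\label{avg}
|j(t)-1|\leq C\big({\rm osc}\,\log\la+{\rm osc}\,\log|q|\big)+O\Big(\ell^2\Big(\frac\theta\tau\sup|\beta|+\theta^c\Big)\Big).
\end{equation}
The oscillations and the supremum are taken on $[t-\tau,t]$, and $C$ is absolute. The choice $\tau=\theta^{1/2}$ gives
\begin{equation}\label{j1}
|j-1|\lesssim\theta^{\sigma/2}\qquad\text{on }[-1/2,0].
\end{equation}

\begin{Lemma}[Damping]\label{damping}
We have $|\beta(0)|\lesssim\theta^{5\sigma/4}$.
\end{Lemma}

\begin{proof}
\step{1}{Linearization} Let $\bar\beta(t)$ be the average of $\beta$ over $[t-\theta^{3/2},t]$. By \eqref{force}, $\bar\beta=\beta+O(\theta^{1/2})$. Set
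$$\Omega^2=\frac{2\pi|q(0)|^2}{c_0\theta^2},\qquad X=\varpi\Big(\frac\la\theta-1\Big),\qquad Y=\frac{\varpi\bar\beta}{\theta\Omega},\qquad Z=\varpi\Big(\frac q{q(0)}-1\Big).$$
Then $\Omega\sim1/(\theta\ell)$, and $|X|+|Z|\lesssim|t|^\sigma$ on $[-1,0]$. In the variable $\tau=\Omega t\leq0$, we define $e_1,e_2,e_3$ by
\begin{equation}\label{lin}
D(\Omega\pa_\tau)Z=X+e_1,\qquad X_\tau=Y+e_2,\qquad Y_\tau=-X-\Re Z+e_3.
\end{equation}
All these functions vanish for $t\leq-3/2$. We claim that, for some constants $k_1,k_3$ and all $\tau\leq0$,
\begin{equation}\label{errors}
|e_1-k_1|+|e_2|+|e_3-k_3|\lesssim\ell^C\theta^{3\sigma/2}\langle\tau\rangle^{1/2}.
\end{equation}

All terms are $O(\ell^C)$, so this is trivial for $t\leq-1/2$. Let $t\in[-1/2,0]$. By \eqref{BC2}, $e_1$ is the sum of three terms:
\begin{itemize}
\item $\zeta_1/q(0)-D(\pa_t)\varpi$, which is $O(\ell^C)$ in $C^{1/11}$;
\item $\xi(1+Z)-X=O(|t|^{2\sigma})$;
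\item an error $O(\ell\theta^c)$.
\end{itemize}
Next, $e_2=O(\ell\theta^{1/2})$. Finally, \eqref{force} and \eqref{etavar} give
$$Y_\tau=\frac12\Big(\frac{j(0)}{(1+X)^3}-\frac{|1+Z|^2}{1+X}\Big)+O\big(\theta^{3\sigma/2}+|t|\big).$$
With \eqref{j1}, this yields
$$e_3=\tfrac12(j(0)-1)+O\big(\theta^{\sigma/2}|t|^\sigma+|t|^{2\sigma}+\theta^{3\sigma/2}\big).$$
Since $|t|\sim\theta\ell|\tau|$, \eqref{errors} follows.

\step{2}{The dispersion relation} Let $D_1(p)=D(\Omega p)$, and let $D_2$ be the same function with $c_*$ replaced by $\bar c_*$. Set
$$\mathfrak a=1+\frac12\Big(\frac1{D_1}+\frac1{D_2}\Big),\qquad\mathfrak d=p^2+\mathfrak a.$$
We claim that
\begin{equation}\label{nozero}
|\mathfrak d(p)|\gtrsim\ell^{-2}\langle p\rangle^2\qquad\text{for }\Re p\geq0.
\end{equation}
By \eqref{D}, $\mathfrak a=1+O(1/\ell)$. So only the neighborhoods of $\pm i$ matter, and by symmetry we may assume $|p-i|\leq1/2$. Let $\ell_1=\ell-\frac12\log\Omega\sim\ell$. Since $\Omega/\nu\leq\theta^{1/2}$,
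$$\mathfrak a=1+\frac1{\ell_1}+\frac{\frac12\log p-\Re c_*}{\ell_1^2}+O(\ell^{-3}).$$
In this region $\Im p^2\geq0$ and $\arg p\geq\pi/3$. Hence $\Im\mathfrak d\gtrsim\ell^{-2}$, which proves \eqref{nozero}.

\step{3}{Conclusion} We solve \eqref{lin} by the Laplace transform, extending the $e_k$ by zero for $\tau>0$:
$$Y=\frac p{\mathfrak d}\Big(e_3-\frac{e_1}{2D_1}-\frac{\bar e_1}{2D_2}\Big)-\frac{\mathfrak a}{\mathfrak d}\,e_2.$$
Let $m$ be one of the multipliers
$$\frac p{\mathfrak d},\qquad\frac p{\mathfrak dD_1},\qquad\frac p{\mathfrak dD_2},\qquad\frac{\mathfrak a}{\mathfrak d}-\frac1{1+p}.$$
It is bounded and analytic in $\Re p>0$, so its kernel is causal. On the imaginary axis, \eqref{D} and \eqref{nozero} give
$$|p^k\pa_p^km|\lesssim\ell^C\min(|p|,|p|^{-1})\qquad\text{for }k\leq2.$$
A dyadic decomposition shows that the kernel $\check m$ has integral zero and satisfies $\int\langle\tau\rangle^{1/2}|\check m|\lesssim\ell^C$. The constants $k_1$ and $k_3$ therefore drop out. By \eqref{errors}, $|Y(0)|\lesssim\ell^C\theta^{3\sigma/2}$.
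\end{proof}

\begin{proof}[End of the proof of Proposition \ref{boot}]
Lemma \ref{damping} applies at every earlier real time, and $\beta=O(\theta^{3/2})$ at artificial times. Hence $|\beta|\lesssim\theta^{5\sigma/4}$ on $[-1,0]$. It follows that
$$|\log\la(t)-\log\la(t')|\leq|t-t'|^\sigma\qquad\text{on }[-1,0]\text{ when }|t-t'|\leq\theta.$$
Now \eqref{avg} with $\tau=\theta$ and Lemma \ref{qholder} give $|j-1|\leq C\theta^\sigma$ on $[-1/2,0]$, with an absolute constant.

For $|t-t'|\geq\theta$ we use the identity
$$2\log\la=\log\eta-2\log|q|-\log(\pi j),$$
together with \eqref{etavar} and Lemma \ref{qholder}. We conclude that
$$|\log\la(t)-\log\la(t')|\leq C_1|t-t'|^\sigma\qquad\text{for all }t,t'\in[-1/2,0],$$
where $C_1$ is absolute. By \eqref{slow}, at most $13$ such windows cover the range in \eqref{holder}. So \eqref{holder} holds with $K/2$ if we choose $K=100C_1$.

Finally, \eqref{slave} follows from \eqref{j1} and Lemma \ref{qholder}. Dividing \eqref{fgr} by $\eta$ and using the same two estimates gives \eqref{increment}.
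\end{proof}

\section{Proof of the main theorems}\label{sec5}

\step{1}{The bootstrap holds up to the blow up time} Let $u_0\in\mathcal O_\alpha$. Since $u_0$ is radial and $E(u_0)<0$, we have $T<\infty$ by \cite{OT}. The hypotheses of Proposition \ref{boot} hold strictly at $t=0$. Lemma \ref{trap} and Proposition \ref{boot} improve all of them. The best constant in \eqref{holder} depends continuously on $t$, because $\la$ is locally Lipschitz and $\sigma<1$. Hence the hypotheses and conclusions of Proposition \ref{boot} hold on $[0,T)$.

The decomposition in Theorem \ref{thm1}(ii) and the bound $\la\leq e^{-c/\alpha}\mu$ now follow from Lemma \ref{trap}. Here the bound $|b|\lesssim\sqrt\alpha\,\theta$ allows us to remove the quadratic phase from the inner bubble.

Suppose that $T-t<\mu(t)^2$ for some $t$. By \eqref{slow} and \eqref{holder}, $\la$ would stay bounded below on $[t,T)$. This is impossible, since $\|\nabla u\|_{L^2}\sim1/\la$. So $\mu(t)^2\leq T-t$, and (ii) is proved.

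\step{2}{Concentrated mass} Fix $\varrho>0$ and let
$$u_\varrho=u-\big(1-\chi(r/\varrho)\big)\tu.$$
For $t$ close to $T$, the function $u_\varrho$ has the form \eqref{dec} with the same parameters. The new $\e$ differs from the old one by $O(e^{-c\varrho/\la})$ in $L^2_-$, and the new $\mu$ is comparable to the old one. By the radial Sobolev inequality, $E(u_\varrho)\leq C_\varrho/\mu$.

Lemma \ref{trap} thus applies to $u_\varrho$, with $\alpha$ replaced by
$$\alpha_\varrho=\max\big(M(u_\varrho)-2M_Q,\ C'_\varrho\mu\big)$$
for a large enough $C'_\varrho$. It gives $\alpha_\varrho\gtrsim1/\ell$ and $M(u_\varrho)\geq2M_Q-C\alpha_\varrho$. Whichever term attains the maximum, we get
$$\int_{r\leq2\varrho}|u(t)|^2\geq2M_Q+\frac c{\ell(t)}-o(1)\qquad\text{as }t\to T.$$
Letting $t\to T$ and then $\varrho\to0$ gives the lower bound in (iii). The upper bound is $m_*\leq M(u_0)$. Theorem \ref{thm1} is proved.

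\step{3}{The ratio of the scales} Let $\tilde\ell=-\frac12\log\eta$. By \eqref{slave},
$$\tilde\ell=\ell+\log\ell+O(1)=\ell\big(1+O(\sqrt\alpha)\big).$$
On an interval as in \eqref{increment}, the increment of $\tilde\ell^{\,3}$ is therefore
$$\frac{3\Gamma^2Q(0)^2}{2\pi^2}\big(1+O(\alpha^{1/3})\big)\int\frac{dt}{\mu^2}+O(e^{-c/\alpha}).$$
The interval $[0,t]$ is the union of $O(1+\int_0^t\mu^{-2})$ such intervals. Summing gives \eqref{law}.

By step 1, $\int_0^t\mu^{-2}\geq\log\frac T{T-t}$. If $\Gamma\neq0$ and $\alpha$ is small, then $\ell(t)\gtrsim|\log(T-t)|^{1/3}$ for $t$ close to $T$. Since $\|\nabla u\|_{L^2}\sim e^\ell/\mu$, we obtain \eqref{rate}. Theorem \ref{thm2} is proved.\qed

\section*{Appendix A}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

This appendix proves Lemma \ref{spec}. Let $(f_1,f_2)$ be a real solution of \eqref{sys}, and set $v_1=f_1+f_2$ and $v_2=f_1-f_2$. Then $L_+v_1=\omega v_2$ and $L_-v_2=\omega v_1$. Let
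$$w=-\frac{Q'}Q>0,\qquad m=r^3Q^2,\qquad Y=2w'-Q^2=Q^2+2w^2-2-\frac{2w}r.$$

\step{1}{Removing the generalized kernel} Define
$$T\xi=\frac{(r^2Q^2\xi)'}{rQ},\qquad T^*v=-\frac1r\Big(\frac vQ\Big)'.$$
These operators are formally adjoint between $L^2(m\,dr)$ and $L^2(r\,dr)$, and $L_-=TT^*$. The function $\xi=-T^*v_2$ is smooth and even in $r$. It satisfies
$$T\xi=-\omega v_1,\qquad T^*L_+T\xi=\omega^2\xi.$$
The operator $T^*L_+T$ annihilates constants, since $T1=2\Lambda Q$.

For a test function $\xi$, put $k=T\xi/Q=r\xi'+2(1-rw)\xi$. The quadratic form of $T^*L_+T$ is $\int(Q^2k'^2-2Q^4k^2)\,r\,dr$. After integrating by parts, it becomes
$$\int\big(\xi''^2+V_0\xi'^2\big)m\,dr,\qquad V_0=\frac3{r^2}+\frac{4w}r+6w'-2Q^2.$$
Thus $T^*L_+T=\pa^*\mathcal A\,\pa$, where $\pa=\pa_r$, $\pa^*=-m^{-1}\pa\,m$ and $\mathcal A=\pa^*\pa+V_0$.

Set $F_1=rQ\xi'$ and $F_2=\omega^{-1}rQ\mathcal A\xi'$. Both are $O(r^2)$ at the origin. Conjugating $\mathcal A$ and $\pa\pa^*$ by $rQ$, we find
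\begin{equation}\label{A1}
(-\Delta+V_1)F_1=\omega F_2,\qquad(-\Delta+V_2)F_2=\omega F_1,
\end{equation}
with
$$V_1=1+\frac4{r^2}+\frac{2w}r+3Y,\qquad V_2=1+\frac4{r^2}-\frac{2w}r+Y.$$
Explicitly,
\begin{equation}\label{A2}
F_1=-\omega v_1+2\Big(w-\frac1r\Big)(v_2'+wv_2).
\end{equation}
If $F_1=0$, then $\xi$ is constant. Hence $\omega^2\xi=0$, and $v_1=v_2=0$.

\step{2}{We have $V_1,V_2>0$ and $V_1V_2>1$} The function $v=r^{1/2}Q$ solves $v''=(1-\frac1{4r^2}-Q^2)v$. The two quantities
$$e^{-r}(v'+v),\qquad v'^2-v^2+\frac{v^2}{4r^2}+\frac{v^4}{2r}$$
are strictly decreasing and tend to zero at infinity. So both are positive, which means
$$w<1+\frac1{2r},\qquad Y>-\frac1{r^2}.$$
Put $x=1/r$ and $k=2w/r$, so that $0<k<2x+x^2$. Then
$$V_1>1+x^2+k,\qquad V_2>1+3x^2-k>1-2x+2x^2>0.$$
The product $(1+x^2+k)(1+3x^2-k)$ is concave in $k$. It exceeds $1$ at $k=0$, and it equals $1+4x^4$ at $k=2x+x^2$. Hence $V_1V_2>1$.

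\step{3}{The case $0<\omega\leq1$} If the solution is in $L^2$, or if it is bounded and $\omega=1$, then $v_1$ and $v_2$ are bounded and their derivatives decay exponentially. At infinity $w\to1$, and its derivatives are $O(r^{-2})$. By \eqref{A1} and \eqref{A2}, $F_j=O(1)$ and $F_j'=O(r^{-2})$. Multiplying \eqref{A1} by $(F_1,F_2)$ therefore produces no boundary term:
$$\int\big(|\nabla F_1|^2+|\nabla F_2|^2+V_1F_1^2+V_2F_2^2-2\omega F_1F_2\big)=0.$$
By step 2, $F_1=F_2=0$.

\step{4}{The case $\omega>1$} Let $k=\sqrt{1+\omega}$. Up to a factor, a nonzero $L^2$ solution satisfies $f_2=-K_0(kr)(1+o(1))$ and $f_1=o(f_2)$ at infinity, and these asymptotics can be differentiated. By \eqref{A2} and \eqref{A1}, both $F_1$ and $-F_2$ are then equivalent to $(k-1)^2K_0(kr)$. So they are positive and decreasing for large $r$.

By \eqref{A1} and step 2, both are subharmonic as long as both are positive. They therefore remain positive and decreasing on all of $(0,\infty)$. This contradicts $F_1(0)=0$, and Lemma \ref{spec} is proved.\qed

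\end{document}
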